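\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\YM}{YM}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\trace}{trace}

\begin{document}

\title[Yang-Mills Energy at Fixed Chern-Simons Number]{On the Least Yang-Mills Energy at Fixed Chern-Simons Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
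\subjclass[2020]{58E15, 81T13, 53C07}

\begin{abstract}
The energy barrier between the vacua of pure Yang-Mills theory on the round $3$-sphere is determined, for every compact simple gauge group and without any symmetry assumption. It is proved that, at each value of the Chern-Simons number, the $L^p$ norm of the curvature is minimized by an explicit homogeneous connection for all $p\geq3/2$, and all smooth minimizers are found. In particular, the sphaleron is the lowest pass between vacua. It is also the non-flat Yang-Mills connection of least energy. The barrier on $\R^3$ computed by Ostrovsky, Carter and Shuryak among spherically symmetric fields is shown to be the true one. The three-dimensional curl-Sobolev inequality of Wang and Zhang is recovered in the limit of weak fields.
\end{abstract}

\maketitle

\section{Introduction}

A non-abelian gauge theory has infinitely many classical vacua, labelled by the integer values of the Chern-Simons number $\CS$. To describe the barrier between two of them one must find the least energy of a field with a prescribed, non-integer value of $\CS$. The field at the top of the barrier is called a sphaleron \cite{KM}. In the electroweak theory the barrier was computed numerically, with spherical symmetry imposed, by Akiba, Kikuchi and Yanagida \cite{AKY}.

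This paper concerns pure Yang-Mills theory, where the problem has an exact candidate solution. On the unit sphere $S^3$ the energy of a connection $A$ is
$$
\YM(A)=\frac12\int_{S^3}|F_A|^2,
$$
and neighbouring vacua are joined by a segment of homogeneous connections $A_s$, $0\leq s\leq1$, with
\begin{equation}\label{curve}
\CS(A_s)=3s^2-2s^3,\qquad \YM(A_s)=48\pi^2s^2(1-s)^2.
\end{equation}
The midpoint $A_{1/2}$ is the sphaleron of Hosotani \cite{Ho}, studied further by van Baal and Hari Dass \cite{vB} and Smilga \cite{Sm}. On $\R^3$ one must also fix the size of the field. Ostrovsky, Carter and Shuryak \cite{OCS} minimized the energy at fixed Chern-Simons number and fixed root mean square radius, within a spherically symmetric ansatz, and arrived at the same curve. It serves as the standard description of the barrier in QCD \cite[\S11.4]{Sh}. As far as we know, it has never been shown that fields without symmetry cannot do better, on either space.

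We shall prove that they cannot. In fact we prove the stronger, conformally invariant statement that
\begin{equation}\label{intro}
\CS(A)\equiv\CS(A_s)\pmod 1\quad\Longrightarrow\quad\int_{S^3}|F_A|^{3/2}\geq\int_{S^3}|F_{A_s}|^{3/2}
\end{equation}
for every compact simple gauge group, with equality only for conformal and gauge transforms of $A_s$. The exponent $3/2$ cannot be lowered. Theories with Higgs fields are not treated.

Speight and Svensson \cite{SS1} proposed that the term $\frac12\int|\phi^*\omega|^2$ of the Faddeev-Hopf energy should be studied by itself, as a functional of Yang-Mills type. For maps $S^3\to S^2$ their first variation formula says that the magnetic field $\ast\phi^*\omega$ is parallel to its own curl. The homogeneous solution, the Hopf map, is stable \cite{SS1} and minimizes the energy at fixed Hopf number \cite{SS2}. Our problem is a non-abelian analogue of theirs. The Hopf number becomes the Chern-Simons number, the Hopf map becomes $A_s$, and a similar parallelism in our field equation is what makes our main estimate work.

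The abelian problem is now well understood. Following work of Rivi\`ere \cite{Ri} and of Guerra, Lamy and Zemas \cite{GLZ}, Wang and Zhang \cite{WZ} found the sharp bound on $\int\alpha\wedge\dd\alpha$ by $\|\dd\alpha\|^2_{L^{3/2}}$ for real $1$-forms $\alpha$, and Zhang \cite{Zh} treated abelian Chern-Simons forms in higher dimensions. The bound of Wang and Zhang is the limit $s\to0$ of \eqref{intro}. We borrow from them the combination of a refined Kato inequality with the Gagliardo-Nirenberg inequality of Del Pino and Dolbeault \cite{DD}. In the non-abelian problem, however, there is no homogeneous quotient to minimize, $\CS$ is defined only modulo integers, and the answer is a curve rather than a constant. The estimate for critical points therefore gives only a relation between the energy and the slope of the barrier, which we exploit as one does for isoperimetric profiles \cite{BP}. Truncating the energy allows us to avoid bubbling altogether.

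Section \ref{first} fixes conventions and computes the first variation. In section \ref{crit} we prove a sharp lower bound for smooth critical connections, and deduce the sharp Yang-Mills energy gap on $S^3$. Section \ref{trunc} extends the bound to the truncated energies. In section \ref{sph} we prove \eqref{intro} and apply it to the barriers on $S^3$ and $\R^3$, and to a model of Faddeev-Hopf type whose topological charge is torsion.

\section{The First Variation}\label{first}

Let $G$ be a compact, simple, simply connected Lie group. We give its Lie algebra $\g$ the invariant inner product for which the long roots have length one; for $\mathfrak{su}(n)$ this is $-2\trace XY$. The non-zero eigenvalues of $\mathrm{ad}\,X$ are values of roots, multiplied by $i$, so
\begin{equation}\label{bracket}
|[X,Y]|\leq|X||Y|\qquad(X,Y\in\g).
\end{equation}
We call $\vartheta_1,\vartheta_2,\vartheta_3\in\g$ a \emph{basic triple} if it is orthonormal and $[\vartheta_1,\vartheta_2]=\vartheta_3$ cyclically. The subalgebra $\mathfrak{su}(2)$ of a long root contains one.

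Let $(S^3,g)$ be the group of unit quaternions with its round metric, and let $\fint=(2\pi^2)^{-1}\int_{S^3}$. Writing $q^{-1}\dd q=-(\sigma_1i+\sigma_2j+\sigma_3k)$ defines an orthonormal coframe, which we declare to be positively oriented. Then $\ast\dd\sigma_i=2\sigma_i$. Components of tensors always refer to an oriented orthonormal frame.

Every $G$-bundle on $S^3$ is trivial, so a connection is a $\g$-valued $1$-form $A$. Its curvature, magnetic field and Chern-Simons number are
$$
F_A=\dd A+\tfrac12[A\wedge A],\qquad B=\ast F_A,\qquad
\CS(A)=\frac1{16\pi^2}\int_{S^3}\langle A\wedge\dd A\rangle+\tfrac13\langle A\wedge[A\wedge A]\rangle.
$$
A gauge transformation $u:S^3\to G$ changes $\CS$ by $\CS(u^{-1}\dd u)$, and this number identifies $\pi_3(G)$ with $\Z$, because the subgroup $SU(2)$ of a long root generates $\pi_3(G)$ \cite{Bo}. Flat connections on $S^3$ are gauge equivalent to $0$, so they have $\CS\in\Z$.

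For a $\g$-valued $1$-form $a$ we write $\nabla a$ for the derivative coupled to $A$ and to the Levi-Civita connection, and put $\curl_Aa=\ast\dd_Aa$ and $\dv_Aa=\sum_i\nabla_ia_i$. The Bianchi identity reads $\dv_AB=0$. Under a variation $\dot A$ of $A$,
\begin{equation}\label{var}
\dot B=\curl_A\dot A,\qquad \dd\CS(\dot A)=\frac14\fint\ip{B}{\dot A}.
\end{equation}
We measure curvature by
$$
N_p(A)=\Big(\fint|B|^p\Big)^{1/p},
$$
so that $\YM=\pi^2N_2^2$. Under a conformal change $g\mapsto\rho^2g$ we have $B\mapsto\rho^{-1}B$ and $|B|\mapsto\rho^{-2}|B|$. Hence the integral $\int|B|^{3/2}$, the tensor $|B|g$ and the $1$-form $|B|^{-1/2}B$ are conformally invariant.

\begin{example}\label{model}
Given a basic triple, let $\theta=\sum_i\sigma_i\vartheta_i$. Then $\ast\dd\theta=2\theta$, $\frac12\ast[\theta\wedge\theta]=\theta$ and $|\theta|=\sqrt3$. For $0\leq s\leq1$ put
$$
A_s=-2s\theta.
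$$
Its magnetic field is $B=-4s(1-s)\theta$, so $N_p(A_s)=4\sqrt3\,s(1-s)$ for all $p$, and \eqref{curve} follows from \eqref{var}. The symbol $A_s$ will denote any connection of this form, whatever the basic triple.
\end{example}

Let $I:\R\to[0,\sqrt3]$ be the continuous function of period one defined by
$$
I(3s^2-2s^3)=4\sqrt3\,s(1-s)\qquad(0\leq s\leq1).
$$
It vanishes precisely on $\Z$, is smooth elsewhere, and there satisfies
\begin{equation}\label{ode}
\frac{(II')^2}{64}=(1-2s)^2=1-\frac{I}{\sqrt3}.
\end{equation}
Our goal is the inequality $N_{3/2}(A)\geq I(\CS(A))$. We need the first variation for slightly more general energies.

\begin{proposition}\label{EL}
Let $p>1$, and let $\Psi\geq0$ be a $C^1$ function on $[0,\infty)$ with $\Psi'(0)=0$ and $|\Psi'(t)|\leq C(1+t)$. Put
$$
N(A)=\Big(\fint\Psi(|B|)\Big)^{1/p},\qquad a=\frac{\Psi'(|B|)}{p|B|}\,B,
$$
with $a=0$ where $B=0$. Suppose that $A\in H^1$ minimizes $N-I\circ\CS$ under smooth variations, and that $0<N(A)\leq I(\CS(A))$. Then
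\begin{equation}\label{field}
\curl_Aa=\lambda B
\end{equation}
holds weakly, for a constant $\lambda$ satisfying
\begin{equation}\label{slope}
\frac{\lambda^2}{4}N(A)^{4-2p}\leq1-\frac{I(\CS(A))}{\sqrt3}.
\end{equation}
\end{proposition}

\begin{proof}
Both $N$ and $I\circ\CS$ are positive at $A$, and so are differentiable along smooth variations. By \eqref{var},
$$
N^{1-p}\fint\ip{a}{\curl_A\dot A}=\frac{I'}{4}\fint\ip{B}{\dot A}.
$$
Since $\curl_A$ is formally self-adjoint, this is \eqref{field} with $\lambda=\frac14N^{p-1}I'$. Thus $\frac14\lambda^2N^{4-2p}=(NI')^2/64$, and \eqref{slope} follows from $N\leq I$ and \eqref{ode}.
\end{proof}

\section{Critical Connections}\label{crit}

In this section we show that solutions of \eqref{field} satisfy an inequality opposite to \eqref{slope}. For a $\g$-valued $1$-form $a$ put
$$
v=|a|,\qquad\tau(a)=\ip{a_1}{[a_2,a_3]}.
$$
The expression $\tau(a)$ is alternating, so it does not depend on the oriented frame. By \eqref{bracket} and the inequality of the means,
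\begin{equation}\label{triple}
-\tau(a)\leq|a_1||a_2||a_3|\leq(v/\sqrt3)^3.
\end{equation}
If equality holds throughout and $v>0$, then the unit vectors $-\sqrt3a_i/v$ form a basic triple. Let $S$ be the symmetric trace-free part of $\nabla a$, so that
\begin{equation}\label{decomp}
\nabla_ia_j=S_{ij}+\tfrac13\delta_{ij}\dv_Aa+\tfrac12\sum_l\epsilon_{ijl}(\curl_Aa)_l.
\end{equation}

\begin{lemma}\label{weitz}
For smooth $A$ and $a$, the vector field $X_i=\sum_j\ip{\nabla_ja_i}{a_j}-\ip{\dv_Aa}{a_i}$ satisfies
\begin{equation}\label{bochner}
\dv X=|S|^2-\tfrac23|\dv_Aa|^2-\tfrac12|\curl_Aa|^2+2v^2+\sum_{i,j}\ip{(F_A)_{ij}}{[a_i,a_j]}.
\end{equation}
The right hand side has integral zero whenever $A,a\in H^1$. If $B=wa$ for a function $w$, the last term equals $6w\tau(a)$.
\end{lemma}

\begin{proof}
The Ricci tensor of $S^3$ is $2g$, so $\sum_i(\nabla_i\nabla_j-\nabla_j\nabla_i)a_i=2a_j+\sum_i[(F_A)_{ij},a_i]$. Hence
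$$
\dv X=\sum_{i,j}\ip{\nabla_ia_j}{\nabla_ja_i}-|\dv_Aa|^2+2v^2+\sum_{i,j}\ip{(F_A)_{ij}}{[a_i,a_j]}.
$$
By \eqref{decomp}, the first sum is $|S|^2+\frac13|\dv_Aa|^2-\frac12|\curl_Aa|^2$, which gives \eqref{bochner}. As $H^1\subset L^4$, the integral of the right hand side is continuous on $H^1\times H^1$, so it vanishes by density. The last statement follows from $(F_A)_{12}=wa_3$ and its cyclic permutations.
\end{proof}

The next lemma is a Kato inequality. For real $1$-forms and $\eta=0$ it corresponds to the estimate used in \cite{WZ}.

\begin{lemma}\label{kato}
Let $0\leq\eta\leq1$. At a point where $v>0$, put $b=a(\nabla v)/v\in\g$. Suppose that $\curl_Aa$ is a real multiple of $a$ and that $\dv_Aa=-(1-\eta)b$ at this point. Then
$$
|S|^2-\tfrac23|\dv_Aa|^2\geq\big(2-\tfrac12\eta^2\big)|\nabla v|^2.
$$
\end{lemma}

\begin{proof}
The matrix $\ip{a_j}{a_l}$ is symmetric and $\curl_Aa$ is parallel to $a$. So the last term of \eqref{decomp} does not contribute to $v\nabla_iv=\sum_j\ip{\nabla_ia_j}{a_j}$, and
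$$
\sum_j\ip{S_{ij}}{a_j}=v\nabla_iv+\tfrac13(1-\eta)\ip{b}{a_i}.
$$
Put $T_{ij}=(a_j\nabla_iv+a_i\nabla_jv)/v-\frac23\delta_{ij}b$. Then
$$
\ip{S}{T}=2|\nabla v|^2+\tfrac23(1-\eta)|b|^2,\qquad|T|^2=2|\nabla v|^2+\tfrac23|b|^2.
$$
Expanding $|S-tT|^2\geq0$, we get
$$
|S|^2-\tfrac23|\dv_Aa|^2\geq\big(2-2(1-t)^2\big)|\nabla v|^2-\tfrac23(t-1+\eta)^2|b|^2.
$$
Now take $t=1-\eta/4$ and use $|b|\leq|\nabla v|$.
\end{proof}

We recall the following case of the theorem of Del Pino and Dolbeault \cite[Theorem 1]{DD}. If $f\in L^3\cap L^4(\R^3)$ and $\nabla f\in L^2$, then
$$
(2\pi^2)^{2/3}\int_{\R^3}f^4\leq\Big(\int_{\R^3}|f|^3\Big)^{2/3}\int_{\R^3}|\nabla f|^2,
$$
with equality only for $f=c/(\ell^2+|x-x_0|^2)$. Wang and Zhang \cite{WZ} deduced that
\begin{equation}\label{GN}
\fint u^4\leq\Big(\fint u^3\Big)^{2/3}\fint\big(|\nabla u|^2+u^2\big)\qquad(0\leq u\in H^1(S^3)).
\end{equation}
We repeat their short argument. Stereographic projection from $y\in S^3$ has conformal factor $\rho_y(x)=1-x\cdot y$, with $|\nabla\rho_y|^2=\rho_y(2-\rho_y)$ and $\dv\nabla\rho_y=3(1-\rho_y)$. For $f=\rho_yu$ the Euclidean inequality becomes
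$$
\fint\rho_yu^4\leq\Big(\fint u^3\Big)^{2/3}\fint\big(\rho_y|\nabla u|^2+(2\rho_y-1)u^2\big),
$$
and \eqref{GN} is the average of this over $y$ and $-y$. In particular, if $u\neq0$ gives equality in \eqref{GN}, then $u^2g=r^2\varphi^*g$ for a constant $r$ and an orientation preserving conformal diffeomorphism $\varphi$ of $S^3$.

From now on, the exponents $p\in[\frac32,2]$ and $\eta\in[0,1]$ are related by
$$
p=\frac{3-\eta}{2-\eta}.
$$

\begin{lemma}\label{scalar}
Suppose that $0\leq v\in H^1(S^3)$ is not zero, and that
\begin{equation}\label{key}
\fint\Big(\big(1-\tfrac14\eta^2\big)|\nabla v|^2+v^2\Big)\leq\fint\Big(\frac{\lambda^2}{4}v^{4-2\eta}+\frac1{\sqrt3}v^{4-\eta}\Big).
\end{equation}
Then $N=(\fint v^{3-\eta})^{1/p}$ satisfies
\begin{equation}\label{gap}
\frac{\lambda^2}{4}N^{4-2p}+\frac{N}{\sqrt3}\geq1.
\end{equation}
If \eqref{gap} is an equality, then so is \eqref{key}. In that case $v$ is constant if $\eta>0$, and $v$ gives equality in \eqref{GN} if $\eta=0$.
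\end{lemma}

\begin{proof}
Write $v=nu$ with $\fint u^{3-\eta}=1$. Then $n^{2-\eta}=N$ and $n^{2-2\eta}=N^{4-2p}$. Define $Y$ by $\fint u^4=Y^{1+\eta}$, so that $Y\geq1$, with equality only if $u$ is constant. The function $q\mapsto\log\fint u^q$ is convex. Comparing it with its chord through $q=3-\eta$ and $q=4$ gives
$$
\fint u^3\leq Y^\eta,\qquad\fint u^{4-\eta}\leq Y,\qquad\fint u^{4-2\eta}\leq Y^{1-\eta}\leq Y,\qquad\fint u^2\geq Y^{\eta-1}.
$$
So the right hand side of \eqref{key} is at most $n^2Y$ times the left hand side of \eqref{gap}. On the other hand, \eqref{GN} gives $\fint(|\nabla u|^2+u^2)\geq Y^{1+\eta/3}$. By the weighted inequality of the means,
\begin{align*}
\fint\Big(\big(1-\tfrac14\eta^2\big)|\nabla u|^2+u^2\Big)&\geq\big(1-\tfrac14\eta^2\big)Y^{1+\eta/3}+\tfrac14\eta^2Y^{\eta-1}\\
&\geq Y^{1+\eta(1-\eta)(2-\eta)/6}\geq Y.
\end{align*}
So the left hand side of \eqref{key} is at least $n^2Y$, and \eqref{gap} follows. Equality in \eqref{gap} forces equality at each step. If $\eta>0$, the inequality of the means is strict unless $Y=1$. If $\eta=0$, the last display is just \eqref{GN}.
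\end{proof}

\begin{proposition}\label{smooth}
Let $\frac32\leq p\leq2$. Let $A$ be a smooth, non-flat connection such that $a=|B|^{p-2}B$ satisfies \eqref{field} wherever $B\neq0$. Then $N=N_p(A)$ satisfies \eqref{gap}. Suppose that equality holds.
\begin{enumerate}
\item If $|B|$ is constant, then $A$ is gauge equivalent to $A_s$ for some $0<s<1$.
\item Otherwise $p=\frac32$, and $A$ is gauge equivalent to $\varphi^*A_s$ for some $0<s<1$ and some orientation preserving conformal diffeomorphism $\varphi$.
\end{enumerate}
\end{proposition}

\begin{proof}
The function $v=|B|^{p-1}$ is continuous, and $\fint v^{3-\eta}=N^p$. On the open set $U=\{v>0\}$ the form $a$ is smooth and $B=v^{1-\eta}a$. The Bianchi identity gives $\dv_Aa=-(1-\eta)b$ there, so Lemma \ref{kato} applies. Since $\curl_Aa$ is parallel to $a$, we also have $\sum_j\ip{\nabla_ja_i}{a_j}=v\nabla_iv$, and therefore
$$
\ip{X}{\nabla v}=v|\nabla v|^2+(1-\eta)v|b|^2\geq0.
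$$
Hence $\int\chi(v)\dv X\leq0$ for every smooth non-decreasing function $\chi$ which vanishes near $0$. We insert \eqref{bochner}, apply Lemma \ref{kato} and let $\chi$ increase to $1$ on $(0,\infty)$. This gives
\begin{equation}\label{pre}
\int_U\Big(\big(1-\tfrac14\eta^2\big)|\nabla v|^2+v^2\Big)\leq\int_U\Big(\frac{\lambda^2}{4}v^{4-2\eta}-3v^{1-\eta}\tau(a)\Big).
\end{equation}
The functions $(v-\varepsilon)_+$ are thus bounded in $H^1$. So $v\in H^1$, and $\nabla v=0$ almost everywhere outside $U$. Now \eqref{key} follows from \eqref{triple}, and \eqref{gap} from Lemma \ref{scalar}.

Suppose that equality holds and that $|B|$ is constant. Then \eqref{key} is an equality, so by \eqref{pre} equality holds in \eqref{triple} at every point. Put $m=N/\sqrt3$, $\zeta=-B/m$ and $\Lambda=\lambda N^{2-p}$. The components of $\zeta$ form a basic triple at each point, so
$$
\ast F_A=-m\zeta,\qquad\curl_A\zeta=\Lambda\zeta,\qquad\tfrac12\ast[\zeta\wedge\zeta]=\zeta.
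$$
Since $\Lambda^2/4+m=1$ and $m>0$, there is $s\in(0,1)$ with $\Lambda=2(1-2s)$ and $m=4s(1-s)$. The connection $A'=A+2s\zeta$ satisfies
$$
\ast F_{A'}=(-m+2s\Lambda+4s^2)\zeta=0,\qquad\curl_{A'}\zeta=(\Lambda+4s)\zeta=2\zeta.
$$
In a gauge where $A'=0$ we therefore have $A=-2s\zeta$ and $\ast\dd\zeta=2\zeta$. A real $1$-form $\alpha$ with $\ast\dd\alpha=2\alpha$ is coclosed, so it has $S=0$ by the integral of \eqref{bochner} with $A=0$. Then $\nabla_i\alpha_j=\sum_l\epsilon_{ijl}\alpha_l$, so $\alpha$ is determined by its value at one point, and lies in the span of the $\sigma_i$. It follows that $\zeta=\sum_i\sigma_i\vartheta_i$ for a constant basic triple, which proves (1).

If equality holds and $|B|$ is not constant, Lemma \ref{scalar} shows that $p=\frac32$ and that $|B|g=v^2g=r^2\varphi^*g$. By conformal invariance, $(\varphi^{-1})^*A$ solves the same equation, has the same value of $N$, and has curvature of constant norm. So (2) follows from (1).
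\end{proof}

Taking $p=2$ and $\lambda=0$, we obtain the following.

\begin{corollary}\label{YMgap}
Every smooth, non-flat Yang-Mills connection on $S^3$ has $\YM(A)\geq3\pi^2$, with equality if and only if it is gauge equivalent to $A_{1/2}$.
\end{corollary}

\begin{remark}
Bourguignon and Lawson \cite{BL} obtained a sharp gap theorem on $S^3$ under a pointwise bound on the curvature. Integral gaps, without sharp constants, are due to Gerhardt \cite{Ge} and Feehan \cite{Fe}, among others. In dimension four a sharp integral gap was proved by Gursky, Kelleher and Streets \cite{GKS}, also by means of a Kato inequality.
\end{remark}

\section{The Truncated Energy}\label{trunc}

To use Proposition \ref{EL} we need minimizers, and these must be regular enough for Lemma \ref{weitz}. We therefore fix $\frac32<p<2$, so that $0<\eta<1$, and replace $|B|^p$ by an integrand of quadratic growth.

For $M>1$ and $v\geq0$, let $[v]$ be the point of $[M^{-1},M]$ nearest to $v$, and put $W(v)=[v]^{1-\eta}$. The map $a\mapsto W(|a|)a$ is Lipschitz and strongly monotone, with constants depending on $M$. Define $\Psi_M$ by
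$$
\Psi_M(0)=0,\qquad\Psi_M'(t)=pv\quad\text{when}\quad t=vW(v),
$$
and put $N_{p,M}(A)=(\fint\Psi_M(|B|))^{1/p}$. The function $\Psi_M$ is convex and increasing, and satisfies the hypotheses of Proposition \ref{EL}. The form $a$ of that proposition is determined by
\begin{equation}\label{const}
B=W(|a|)a.
\end{equation}
As $t$ increases, $v$ increases and $v/t$ does not. Moreover $v\leq t^{p-1}$ for $v\leq M^{-1}$, $v=t^{p-1}$ for $M^{-1}\leq v\leq M$, and $v\geq t^{p-1}$ for $v\geq M$. It follows that
\begin{gather}
\tfrac p2W(v)v^2\leq\Psi_M(t)\leq pW(v)v^2,\qquad W(v)\leq1+v^{1-\eta},\label{psi1}\\
\Psi_M(t)\geq t^p-M^{\eta-3}\ \text{ for all }t,\qquad\Psi_M(t)\leq t^p\ \text{ if }v\leq M.\label{psi2}
\end{gather}
In particular, $N_{p,M}(A)\to N_p(A)$ as $M\to\infty$ for each smooth $A$.

\begin{lemma}\label{reg}
If $A\in H^1$ and $a\in L^2$ satisfy \eqref{const}, and \eqref{field} holds weakly, then $a\in H^1$.
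\end{lemma}

\begin{proof}
Let $f_1=\dd a$ and $f_2=\dd\ast B$, the derivatives being uncoupled. By \eqref{field} and the Bianchi identity,
\begin{equation}\label{rhs}
|f_1|+|f_2|\leq C(1+|A|)|a|.
\end{equation}
There are no harmonic $1$-forms on $S^3$, so the Hodge decomposition gives
$$
\ip{\alpha}{\beta}_{L^2}\leq C\big(\|\dd\alpha\|_{H^{-1}}\|\beta\|_{L^2}+\|\alpha\|_{L^2}\|\dd\ast\beta\|_{H^{-1}}\big)
$$
for $1$-forms $\alpha,\beta\in L^2$. For $h\in S^3$, let $D_h$ be pullback by left translation by $h$, minus the identity, and let $|h|$ be the distance from $h$ to $1$. The operator $D_h$ commutes with $\dd$ and $\ast$. Take $\alpha=D_ha$ and $\beta=D_hB$. Since \eqref{const} is Lipschitz and strongly monotone, we get
$$
\|D_ha\|_{L^2}\leq C\big(\|D_hf_1\|_{H^{-1}}+\|D_hf_2\|_{H^{-1}}\big).
$$
If $f_1,f_2\in H^{r-1}$ with $0<r\leq1$, the right hand side is $O(|h|^r)$. By the usual description of Sobolev spaces through differences, $a$ then lies in $H^{r'}$ for every $r'<r$, and in $H^1$ if $r=1$.

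We apply this three times, using \eqref{rhs} and $A\in L^6$. First, $f_i\in L^{3/2}\subset H^{-1/2}$, so $a\in H^{1/4}\subset L^{12/5}$. Next, $f_i\in L^{12/7}\subset H^{-1/4}$, so $a\in H^{1/2}\subset L^3$. Finally $f_i\in L^2$, so $a\in H^1$.
\end{proof}

\begin{proposition}\label{limit}
For a sequence of values $M\to\infty$, let $A^M\in H^1$ and $a^M\in L^2$ be weak solutions of \eqref{field} and \eqref{const} with multipliers $\lambda_M$. If $\lambda_M\to\lambda\in\R$ and $N_{p,M}(A^M)\to N\in(0,\infty)$, then \eqref{gap} holds.
\end{proposition}

\begin{proof}
Fix $M$ and drop it from the notation. By Lemma \ref{reg}, $a$ and $v=|a|$ are in $H^1$. We expand $\dv_A(W(v)a)=0$ by the chain rule. Almost everywhere on $\{M^{-1}<v<M\}$ this gives $\dv_Aa=-(1-\eta)b$, and almost everywhere on the complement it gives $\dv_Aa=0$. We apply Lemma \ref{kato} on the first set, and the same lemma with $\eta$ replaced by $1$ on the second; where $v=0$ we have $\nabla v=0$ almost everywhere and there is nothing to prove. Lemma \ref{weitz} and \eqref{triple} then give
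\begin{equation}\label{keyM}
\fint\Big(\frac34|\nabla v|^2+\frac{1-\eta^2}{4}|\nabla[v]|^2+v^2\Big)\leq\fint\Big(\frac{\lambda_M^2}{4}W^2v^2+\frac1{\sqrt3}Wv^3\Big),
\end{equation}
where $W=W(v)$.

We claim that $v$ is bounded in $H^1$ independently of $M$. By \eqref{psi1}, $\fint Wv^2$ is bounded, $W\leq2+v$, and $Wv^{5+\eta}\leq C(1+v^6)$. So the right hand side of \eqref{keyM} is at most $C(1+\fint Wv^3)$, and by H\"older's inequality
$$
\fint Wv^3\leq\Big(\fint Wv^2\Big)^{\frac{2+\eta}{3+\eta}}\Big(\fint Wv^{5+\eta}\Big)^{\frac1{3+\eta}}\leq C\Big(1+\|v\|_{H^1}^{6/(3+\eta)}\Big).
$$
The exponent $6/(3+\eta)$ is less than $2$, so the claim follows from \eqref{keyM}.

Along a subsequence, the functions $v_M=|a^M|$ converge to some $v_\infty\geq0$ weakly in $H^1$, strongly in $L^4$, and almost everywhere. The truncations $[v_M]$ converge to $v_\infty$ almost everywhere, and hence also weakly in $H^1$. By \eqref{psi2}, the three densities $W^2v_M^2$, $Wv_M^3$ and $\Psi_M(Wv_M)$ converge almost everywhere to $v_\infty^{4-2\eta}$, $v_\infty^{4-\eta}$ and $v_\infty^{3-\eta}$ respectively. By \eqref{psi1} they are bounded by $C(1+v_M^4)$, so their integrals converge. Thus $\fint v_\infty^{3-\eta}=N^p>0$, and $v_\infty$ satisfies \eqref{key} by weak lower semicontinuity of the left hand side of \eqref{keyM}. Lemma \ref{scalar} completes the proof.
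\end{proof}

\section{The Sphaleron}\label{sph}

We can now state our main results.

\begin{theorem}\label{main}
Let $G$ be a compact, simple, simply connected Lie group and $A$ a smooth $G$-connection on $S^3$. Define $s\in[0,1)$ by $\CS(A)\equiv3s^2-2s^3\pmod1$. Then
$$
N_p(A)\geq N_p(A_s)=4\sqrt3\,s(1-s)\qquad(\tfrac32\leq p<\infty).
$$
For $p>\frac32$, equality holds if and only if $A$ is gauge equivalent to $A_s$. For $p=\frac32$, it holds if and only if $A$ is gauge equivalent to $\varphi^*A_s$ for an orientation preserving conformal diffeomorphism $\varphi$ of $S^3$.
\end{theorem}

In particular, $\YM(A)\geq48\pi^2s^2(1-s)^2$. Along a path joining vacua with different Chern-Simons numbers, $\CS$ takes a value in $\frac12+\Z$. This gives the following.

\begin{corollary}
Every path of smooth connections, continuous in $C^1$, which joins flat connections with different Chern-Simons numbers contains a connection with $\YM\geq3\pi^2$. If $\YM\leq3\pi^2$ along the whole path, then it passes through a gauge transform of the sphaleron $A_{1/2}$.
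\end{corollary}

The second theorem solves the minimization problem of \cite{OCS} without the assumption of symmetry. For a connection on $\R^3$, we define $\CS(A)$ by the same integral as before, and the energy and radius by
$$
E=\frac12\int_{\R^3}|F_A|^2,\qquad R^2=\frac1{2E}\int_{\R^3}|x|^2|F_A|^2.
$$

\begin{theorem}\label{flat}
Let $A\in L^3(\R^3)$ be a $G$-connection whose first derivatives lie in $L^{3/2}$, and suppose that $0<E,R<\infty$. If $\CS(A)\equiv3s^2-2s^3\pmod1$ with $0\leq s<1$, then
$$
ER\geq48\pi^2s^2(1-s)^2.
$$
For $0<s<1$, equality is attained by the stereographic image of $A_s$ and its dilations.
\end{theorem}

For the proofs we use Uhlenbeck's compactness theorem \cite{Uh}, \cite[Theorem A]{We}: if $p>\frac32$, a sequence of $W^{1,p}$ connections on $S^3$ with curvature bounded in $L^p$ has a subsequence which, after $W^{2,p}$ gauge transformations, converges weakly in $W^{1,p}$. The embedding $W^{1,p}\subset L^{2p}$ is compact and $2p>3$. So along such a subsequence the curvatures converge weakly in $L^p$ and the Chern-Simons numbers converge. The facts that $\CS$ is gauge invariant modulo $\Z$, and that flat connections are gauge equivalent to $0$, remain true in this class. In particular,
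\begin{equation}\label{small}
I(\CS(A))\to0\quad\text{as}\quad N_p(A)\to0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\frac32<p<2$, and suppose that some smooth connection satisfies $N_p-I\circ\CS<-\varepsilon$ with $\varepsilon>0$. For all large $M$, the gauge invariant functional
$$
\Phi_M=N_{p,M}-I\circ\CS
$$
on $H^1$ connections then has infimum less than $-\varepsilon$. Along a minimizing sequence $N_{p,M}$ is bounded, and $\Psi_M(t)\geq c_Mt^2$ by \eqref{psi1}, so the curvatures are bounded in $L^2$. By Uhlenbeck's theorem and the convexity of $\Psi_M$, the infimum is attained at some $A^M\in H^1$. Write $n_M=N_{p,M}(A^M)$ and $I_M=I(\CS(A^M))$. Then
\begin{equation}\label{deficit}
n_M+\varepsilon\leq I_M\leq\sqrt3.
\end{equation}
We have $N_p(A^M)^p\leq n_M^p+M^{\eta-3}$ by \eqref{psi2}, and $I_M\geq\varepsilon$. So \eqref{small} shows that $n_M$ is bounded away from zero for large $M$. By Proposition \ref{EL} and \eqref{deficit}, $A^M$ solves \eqref{field} with a multiplier $\lambda_M$ satisfying
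$$
\frac{\lambda_M^2}{4}n_M^{4-2p}+\frac{n_M}{\sqrt3}\leq1-\frac{I_M-n_M}{\sqrt3}\leq1-\frac{\varepsilon}{\sqrt3}.
$$
Hence $n_M$ and $\lambda_M$ converge along a subsequence, and their limits contradict Proposition \ref{limit}.

We conclude that $N_p(A)\geq I(\CS(A))$ for all smooth $A$ and all $\frac32<p<2$. Letting $p$ decrease to $\frac32$ gives the inequality for $p=\frac32$, and H\"older's inequality gives it for all larger $p$.

Suppose now that $N_{3/2}(A)=I(\CS(A))$. If $s=0$ then $A$ is flat, so it is gauge equivalent to $A_0=0$. If $s>0$, then $A$ is a minimizer of $N_{3/2}-I\circ\CS$, and Proposition \ref{EL} applies with $\Psi(t)=t^{3/2}$. Comparing \eqref{slope} with \eqref{gap}, we see that equality holds in Proposition \ref{smooth}. So $A$ is gauge equivalent to some $\varphi^*A_{s'}$, and $s'=s$ because the Chern-Simons numbers agree modulo $\Z$. If equality holds for some $p>\frac32$, then it holds for $p=\frac32$ and $|B|$ is constant, so case (1) of Proposition \ref{smooth} applies. The converse statements follow from Example \ref{model} and conformal invariance.
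\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
By Theorem \ref{main} and conformal invariance,
$$
\int_{\R^3}|F_A|^{3/2}\geq2\pi^2I(\CS(A))^{3/2}
$$
for smooth $A$ of compact support. Such forms are dense for the norm $\|A\|_{L^3}+\|\partial A\|_{L^{3/2}}$, and both sides are continuous in this norm, so the inequality holds for the given $A$. Dilations preserve $ER$ and $\CS$, so we may assume that $R=1$. Let $\rho=2/(1+|x|^2)$. Then $\int\rho^3=2\pi^2$ and $\int\rho^{-1}|F_A|^2=2E$, and H\"older's inequality gives
$$
\int_{\R^3}|F_A|^{3/2}\leq(2E)^{3/4}(2\pi^2)^{1/4}.
$$
Therefore $E\geq\pi^2I(\CS(A))^2=48\pi^2s^2(1-s)^2$. The stereographic image of $A_s$ has $|F_A|$ proportional to $\rho^2$. It has $R=1$ and gives equality at each step.
\end{proof}

\begin{remark}
Theorem \ref{main} fails for every $p<\frac32$. Indeed, as $\varphi$ tends to infinity in the conformal group, the curvature of $\varphi^*A_s$ stays bounded in $L^{3/2}$ and tends to zero in measure. So $N_p(\varphi^*A_s)\to0$, while $\CS$ is unchanged.
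\end{remark}

\begin{remark}
Let $\alpha$ be a real $1$-form, and apply Theorem \ref{main} to $A=t\alpha\vartheta_3$. Since $I(c)\sim4|c|^{1/2}$ as $c\to0$, the limit $t\to0$ gives
$$
\Big|\int_{S^3}\alpha\wedge\dd\alpha\Big|\leq\pi^2\Big(\fint|\dd\alpha|^{3/2}\Big)^{4/3}.
$$
This is the three-dimensional inequality of \cite{WZ}. For $\dd\alpha=\phi^*\omega$ it contains the minimality of the Hopf map proved in \cite{SS2}.
\end{remark}

We end by returning to the setting of \cite{SS1}. Theorem \ref{main} gives sharp topological energy bounds even when the charge is torsion, and so cannot be computed by integrating the pullback of a closed form.

\begin{example}
Let $n\geq5$, and let $\Omega$ be the curvature of the canonical connection on the bundle $SU(n)\to SU(n)/SO(n)$. For smooth maps $\phi:S^3\to SU(n)/SO(n)$, the analogue of the strongly coupled Faddeev-Hopf energy is
$$
E(\phi)=\frac12\int_{S^3}|\phi^*\Omega|^2.
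$$
Our inner product on $\mathfrak{so}(n)$ is $-\trace XY$, which is half of the one induced from $\mathfrak{su}(n)$. Hence $\pi_3(SO(n))$ maps onto $2\Z\subset\pi_3(SU(n))$, and $\pi_3(SU(n)/SO(n))=\Z_2$. We claim that \emph{the minimum of $E$ on the non-trivial class is $3\pi^2$.}

Lift $\phi$ to $\hat\phi:S^3\to SU(n)$, and split $\hat\phi^{-1}\dd\hat\phi=A+\psi$ into its real and imaginary parts. Then $A$ is the pullback of the canonical connection, so $E(\phi)=\YM(A)$. The Maurer-Cartan equation gives $F_{A+t\psi}=(1-t^2)F_A$, whose values are orthogonal to those of $\psi$. By \eqref{var}, the $\mathfrak{su}(n)$ Chern-Simons number of $A+t\psi$ is independent of $t$. So the class of $\hat\phi$ in $\pi_3(SU(n))=\Z$ is $2\CS(A)$, where $\CS(A)$ is computed in $\mathfrak{so}(n)$. Thus $\phi$ is essential precisely when $\CS(A)\in\frac12+\Z$, and in that case Theorem \ref{main}, with $G=\mathrm{Spin}(n)$, gives $E(\phi)\geq3\pi^2$.

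To see that the bound is attained, let $L_q$ be left multiplication by the quaternion $q$ on $\R^4$, and let $J$ be right multiplication by a unit imaginary quaternion. The operator $P=\frac12(1-iJ)$ is an orthogonal projection of $\mathbb{C}^4$ commuting with every $L_q$. For the map $\hat\phi(q)=L_qP+1-P\in SU(4)\subset SU(n)$, we find $A=\frac12L_{q^{-1}\dd q}$, which is the sphaleron $A_{1/2}$.
\end{example}

\end{document}
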